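\documentclass{article}
\usepackage[leqno,fleqn]{amsmath}
\usepackage{amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{\texttt{Claim}}
\makeatletter
\@addtoreset{claim}{theorem}
\makeatother
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Desingularisation of minimal surfaces by min-max}
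\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\abstractname}{\vspace{-\baselineskip}}
\begin{abstract}
\noindent\textsc{Abstract.} We prove that a non-degenerate closed immersed minimal surface in a Riemannian $3$-manifold is a varifold limit of closed embedded minimal surfaces, provided its self-intersections are transverse double curves. No symmetry or curvature condition is needed. For a generic metric of positive Ricci curvature it follows that the closure of the space of embedded minimal surfaces contains the sum of any two distinct elements, and that the areas of these surfaces become dense at infinity.
\end{abstract}

\section{Introduction}

In \cite{lawson}, H.B. Lawson constructed embedded minimal surfaces of every genus in the round $S^3$.
One of his sequences converges to two orthogonal great spheres, whose common circle is replaced by a chain of small handles.
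Thus the space of embedded minimal surfaces can be non-compact even under an area bound, and its closure can contain a surface that crosses itself.
The desingularisation problem asks whether crossing minimal surfaces can be approximated in this way in an arbitrary $3$-manifold.

We answer this for closed surfaces that cross along double curves.
Let $\Sigma$ be a closed immersed minimal surface in a Riemannian $3$-manifold, with no non-trivial Jacobi field, no tangency and no triple point.
We prove that $\Sigma$ is a varifold limit of closed embedded minimal surfaces (Theorem \ref{main}).
For a generic metric the theorem can be iterated, so every finite sum of distinct connected embedded minimal surfaces is such a limit.
If in addition the Ricci curvature is positive, then for each $\eps>0$ every interval $(A,A+\eps)$ with $A$ large contains the area of a connected embedded minimal surface.

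For general metrics, non-compactness of the space of minimal hypersurfaces was studied by N.S. Aiex \cite{aiex}, using the Lusternik-Schnirelmann argument of F.C. Marques and A. Neves \cite{mn}.
He obtained unbounded $\textup{index}+\textup{area}$ for analytic or bumpy metrics of positive Ricci curvature.
The later works \cite{zhou,cm,li-index,stevens-sun} give large area or large index in much greater generality, but they do not prescribe a limit.
Doublings, which converge to twice a given surface, were constructed for generic metrics by A.C.-P. Chu and D. Stern \cite{chu-stern}.
Desingularisations have been obtained in special configurations, by gluing \cite{traizet,kap97,kw} and by equivariant min-max \cite{pr,ketover}.

The closest earlier statement is a general gluing theorem announced by N. Kapouleas \cite{kap05,kap11}; we are not aware that its full proof has appeared.
Besides our hypotheses, it assumes that the pieces into which the double curves cut $\Sigma$ are non-degenerate for the Dirichlet problem.
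We do not need that assumption.
On the other hand, we do not determine the genus of the approximating surfaces or the shape of their handles, and our method is limited to dimension three.

The proof is variational.
We smooth the crossing according to the sign of a trigonometric polynomial and apply Simon-Smith min-max to the resulting family.
A similar family, for two great spheres, was used by Chu \cite{chu} (see also \cite{clw}).
Isotopies cannot create handles, and we combine this with the Sturm-Hurwitz argument to show that the width is close to the area of $\Sigma$.
That estimate is modelled on B. White's local minimax property \cite{white-minimax}.
M. Struwe's monotonicity trick \cite{struwe} then keeps the min-max surface near $\Sigma$, at the price of a small change of metric.
The change is removed by an area estimate based on a dilation field, as in L. Simon's work on cylindrical cones \cite{simon}.

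Section 2 sets up coordinates and recalls the min-max theory.
Section 3 bounds the width from below, and Section 4 contains the area estimate.
The main theorem and its consequences are proved in Section 5.

\section{Preliminaries}

Let $\Sigma$ be a closed immersed minimal surface in a Riemannian $3$-manifold $(M,g)$.
It may be disconnected or one-sided.
We write $|\Sigma|$ for its area, $d=\dist(\cdot,\Sigma)$ and $N_h=\{d\leq h\}$.
The index form on normal sections is
\[
Q(u,u)=\int_\Sigma|\nabla u|^2-q|u|^2,\qquad q=|A|^2+\textup{Ric}(\nu,\nu).
\]
We assume throughout that $\Sigma$ is \emph{non-degenerate}, that is, $Q$ has no kernel.
Let $\varphi_1,\ldots,\varphi_I$ be orthonormal eigensections spanning the negative eigenspaces.

We also assume that $\Sigma$ has \emph{simple crossings}: at most two sheets pass through any point, and they are transverse.
The double points then form a closed curve $\Gamma$, which we suppose non-empty.
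By transversality, every smooth normal section of $\Sigma$ is the normal part of an ambient vector field.

\medskip
\noindent\textbf{Coordinates near the Double Curve}

Identify each component $\Gamma_i$ of $\Gamma$ with $\R/2\pi\Z$ and pass to the universal cover of its tubular neighbourhood.
There $\Sigma$ consists of two sheets $\Sigma_1,\Sigma_2$, with signed distance functions $t_1,t_2$.
Put $r=(t_1^2+t_2^2)^{1/2}$.
The deck transformation acts on $(t_1,t_2)$ by a signed permutation, so it multiplies $t_1t_2$ by a sign.
A \emph{signed function} on $\Gamma$ is a function with $s(\theta+2\pi)=\pm s(\theta)$ on each component, for that sign.
Integrals over $\Gamma$ are taken over one period of each component, and $|\Gamma|=\int_\Gamma d\theta$.

Let $\vartheta$ be the nearest point projection onto $\Gamma$.
On $\Sigma_a$ put $\theta_a=\vartheta$, and let $x_a$ be the function vanishing on $\Gamma$ for which $dx_a\wedge d\theta_a$ is the area form.
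Extend both by the nearest point projection onto $\Sigma_a$.
Then $(x_a,\theta_a,t_a)$ are coordinates and $\theta_a-\vartheta=O(r^2)$.
The area density of the level sets of $t_a$ is $\omega=1-\frac12qt_a^2+O(|t_a|^3)$.

Let $V_1=\{2|t_1|\leq|t_2|\}$ and $V_2=\{2|t_2|\leq|t_1|\}$.
Choose $\beta(t_1,t_2)$ homogeneous of degree zero, smooth off the origin and even in each variable, with $\beta=0$ on $V_1$ and $\beta(t_2,t_1)=1-\beta(t_1,t_2)$.
Define
\[
\theta=(1-\beta)\theta_1+\beta\theta_2,\qquad e=\nabla\theta/|\nabla\theta|.
\]
This function is $C^1$, it is smooth off $\Gamma$, and it equals $\theta_a$ on $V_a$.
Outside $V_a$ we have $r\leq3|t_a|$.
Since $\partial_{\theta_a}$ is tangent to $\Gamma$, it follows that
\begin{equation}\label{theta}
|\theta-\theta_a|+|\partial_{\theta_a}(\theta-\theta_a)|\leq Ct_a^2,\qquad|\nabla(\theta-\theta_a)|\leq C|t_a|.
\end{equation}

For $0<h\ll\rho\ll1$ define the \emph{tube}
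\[
T=T(\rho)=\bigcup_{a=1,2}\{|t_a|\leq h,\ |x_a|\leq\rho\}.
\]
The rest of $N_h$ is the normal interval bundle over the surface $\Sigma^\rho$ obtained from $\Sigma$ by removing the strips $|x_a|<\rho$.
The \emph{slices} $D_\theta$ are the level sets of $\theta$ in $T$.
In the coordinates $(t_1,t_2)$, a slice is the cross
\[
\mathsf C=\{\min(|t_1|,|t_2|)\leq h\}
\]
with its four arms truncated.
Its boundary consists of four \emph{ends}, where $x_a=\pm\rho$, and four \emph{sides}, which lie in $\partial N_h$.
A side is \emph{positive} or \emph{negative} according to the sign of $t_1t_2$.

On slices we use the length element $d\ell=|\nabla\theta|^{-1}ds$.
On a surface with unit normal $\nu$, the coarea formula reads
\begin{equation}\label{coarea}
d\ell\,d\theta=(1-\langle\nu,e\rangle^2)^{1/2}\,dA.
\end{equation}
The constants $c,C>0$ below do not depend on $\rho$ or $h$ unless we say so.

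\begin{lemma}\label{length}
Write $x=x_a$ and $t=t_a$. On each slice,
\begin{equation}\label{metric}
(1-Ct^2)\sqrt{dx^2+c\,dt^2}\leq d\ell\leq(1+Ct^2)\sqrt{dx^2+C\,dt^2}.
\end{equation}
Let $\gamma$ be a path in a slice from the end $x=-\rho$ to the end $x=\rho$, with endpoints at heights $t=y^-$ and $t=y^+$.
Put $X(\gamma)=\int_\gamma(\sqrt{dx^2+c\,dt^2}-dx)$. Then
\[
(\osc_\gamma t)^2\leq C\rho X(\gamma),\qquad\ell(\gamma)\geq2\rho+\tfrac12X(\gamma)-C\rho(y^-)^2.
\]
In particular $\ell(\gamma)\geq2\rho+J(y^+,y^-)$, where, for fixed $c_0,C_0>0$,
\[
J(y^+,y^-)=\frac{c_0}{\rho}(y^+-y^-)^2-C_0\rho\big((y^+)^2+(y^-)^2\big).
\]
\end{lemma}
\begin{proof}
The metric dual to $d\ell^2$ assigns to a covector $\alpha$ the norm $|\alpha\wedge d\theta|$.
By \eqref{theta} and $\omega=1+O(t^2)$ we have $|dx\wedge d\theta|^2=1+O(t^2)$ and $\langle dx\wedge d\theta,dt\wedge d\theta\rangle=O(t)$.
Also $|dt\wedge d\theta|$ is bounded above and below.
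This gives \eqref{metric}.

Next, $(2\rho+X)^2\geq4\rho^2+c(\osc t)^2$ and $\osc t\leq C\rho$, which gives the oscillation bound.
Therefore $\sup t^2\leq2(y^-)^2+C\rho X$.
Insert this and $\sup|t|\leq C\rho$ in $\ell(\gamma)\geq(1-C\sup t^2)(2\rho+X)$.
\end{proof}

\noindent\textbf{Simon-Smith Min-max Theory}

A \emph{family} is a varifold continuous map $\Phi$ on a compact set $K\subset\R^m$ whose values are compact surfaces, smooth and embedded outside a bounded number of points.
If the surfaces lie in the interior of a compact manifold $N$, a \emph{deformation} of $\Phi$ is a homotopy $\psi_{x,\tau}(\Phi(x))$, $\tau\in[0,1]$.
Here the $\psi_{x,\tau}:N\to N$ are embeddings, continuous in $(x,\tau)$ for the smooth topology, and $\psi_{x,0}=\textup{id}$.

\begin{definition}
A surface is $(\eps,\delta)$-\emph{almost minimising} in an open set $U$ if no isotopy supported in $U$ lowers its area by $\eps$ while never raising it by more than $\delta$.
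An $L$-\emph{nest} is a collection of $L$ small concentric annuli, the inner radius of each being more than ten times the outer radius of the next.
\end{definition}

We use the regularity theorem of Simon and Smith \cite{smith} in the following form.

\begin{theorem}[{\cite[Theorem 7.1]{cd}, \cite[Appendix]{cgk}}]\label{regularity}
Let $S_j$ be compact surfaces in a Riemannian $3$-manifold, smooth and embedded outside a bounded number of points, which converge to a compactly supported stationary varifold $W$.
Suppose there are $L$, $\kappa>0$ and $\eps_j\to0$ such that $S_j$ is $(\eps_j,\kappa\eps_j)$-almost minimising in some annulus of every $L$-nest.
Then $W$ is a closed embedded minimal surface with integer multiplicities.
\end{theorem}

The next lemma is the usual pull-tight and combinatorial argument \cite{pitts,cd,cgk}.
We give the proof because we need the rate in its conclusion.

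\begin{lemma}\label{minmax}
Let $N$ be a compact $3$-manifold with strictly convex boundary.
Let $\Phi_j$ be families in its interior, with a common domain and a common bound on the number of singular points.
Suppose $\max\area\Phi_j\leq w+\eta_j$, where $\eta_j\downarrow0$, and fix $\delta\in(0,w)$.
Assume that no $\Phi_j$ has a deformation that is trivial where $\area\Phi_j\leq w-\delta$, keeps the area below $w+\delta$, and ends with maximal area less than $w$.

Then, along a subsequence, there are $x_j$ with $\area\Phi_j(x_j)\geq w-2\eta_j$ such that $\Phi_j(x_j)$ converges to a closed embedded minimal surface with multiplicities in the interior of $N$.
\end{lemma}
\begin{proof}
Let $\{Z_i\}$ be $C^1$-dense among the smooth vector fields pointing weakly inwards along $\partial N$.
For a varifold $S$ let $a_i(S)=\max(0,-\delta S(Z_i))$.
Put $Z(S)=\sum\lambda_ia_i(S)Z_i$ and $a(S)=\sum\lambda_ia_i(S)^2$, with $\lambda_i>0$ decreasing fast enough for smooth convergence.
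Flow $S=\Phi_j(x)$ along $Z(S)$ for time $\eta_j^{2/3}$, cut off to zero as $\area S$ decreases from $w-\delta/2$ to $w-\delta$.
For large $j$ the resulting family $\Phi_j'$ has area at most $\area\Phi_j+\eta_j$.
Where $\area S\geq w-\delta/2$ it satisfies
\[
\area\Phi_j'(x)\leq\area S-\eta_j^{2/3}a(S)+\eta_j.
\]
So if $\area\Phi_j'(x_j)\geq w-\eta_j$, then $\area\Phi_j(x_j)\geq w-2\eta_j$, and $\Phi_j(x_j)$ and $\Phi_j'(x_j)$ subconverge to the same $W$, with $a(W)=0$.
Test this with $\chi(\varrho)\nabla\varrho$, where $\varrho=\dist(\cdot,\partial N)$ and $\chi\geq0$ is a non-increasing cutoff.
By convexity $W$ has no mass near $\partial N$, hence it is stationary.

It remains to choose such an $x_j$ for which $\Phi_j'(x_j)$ is $(5\eta_j,2^{-m-2}\eta_j)$-almost minimising in some annulus of every $3^m$-nest.
Suppose there is none, and cover $\{\area\Phi_j'\geq w-\eta_j\}$ by cubes of a fine grid, slightly enlarged.
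By compactness each cube has a nest and, in each of its annuli, an isotopy that works on the whole cube: it lowers the area by $4\eta_j$ and never raises it by more than $2^{-m-1}\eta_j$.

We select one annulus per cube so that overlapping cubes receive disjoint annuli, as in \cite[Lemma 3.1]{li-high}.
Among the cubes not yet treated, select an annulus of least outer radius, and discard the annuli of the neighbouring cubes that meet it.
Each neighbour loses at most one annulus, and a cube has fewer than $3^m$ neighbours, so the process can be completed.
Now run the selected isotopies, with cutoffs in $x$ equal to one on the original cubes.
At most $2^m$ of them act on any surface, and their supports are disjoint.
The final areas are at most $w-\eta_j/2$, contrary to our assumption.
\end{proof}

\section{Width of a Family of Smoothings}

A crossing can be smoothed in two ways, by joining either pair of opposite quadrants, and both lower the area to first order.
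We show that no other mechanism lowers the area near $\Sigma$, apart from the unstable directions.
We then construct a family which always contains a surface alternating rapidly between the two smoothings.

\begin{definition}
A compact surface $S$ of finite area in the interior of $N_h$, smooth and embedded outside finitely many points, is \emph{admissible} if $S+\Sigma=\partial R$ modulo $2$ for a region $R$ away from $\partial N_h$.
Almost every normal fibre over $\Sigma^\rho$ then meets $S$ in an odd number $n$ of points $y_1<\cdots<y_n$.
The \emph{height} of $S$ is the $BV$ normal section $u=y_1-y_2+\cdots+y_n$, and its \emph{moment} is
\[
\mathbf m(S)=\Big(\int_{\Sigma^\rho}\langle u,\varphi_i\rangle\Big)_{i=1}^I.
\]
We let $\Theta^\pm(S)$ be the set of $\theta$ for which a path in $D_\theta\setminus S$ joins the two sides of sign $\pm$.
\end{definition}

The sets $\Theta^+(S)$ and $\Theta^-(S)$ are open.
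They are disjoint, because sides of opposite sign are separated by $S$.
The height satisfies $|u|\leq h$, and it depends continuously on $R\in L^1$.
We write $u_a^\pm(\theta)$ for the traces of $u$ on $x_a=\pm\rho$, and $E(z)=\sqrt{1+z^2}-1$.

\begin{lemma}\label{coercive}
There is $\kappa>0$ with the following property.
Let $\rho\leq\kappa$, and let $u$ be a $BV$ normal section over $\Sigma^\rho$ with $|u|\leq\kappa$.
If $u$ is orthogonal to $\varphi_1,\ldots,\varphi_I$ over $\Sigma^{\rho'}$ for some $\rho'\in[\rho,2\rho]$, then
\[
(1-2\kappa)\int E(|Du|)-\frac12\int(q+\kappa)|u|^2+\sum_a\int_\Gamma J(u_a^+,u_a^-)\,d\theta\geq0.
\]
\end{lemma}
\begin{proof}
Suppose the inequality fails for a sequence with $\kappa\to0$, and put $\alpha=\|u\|_{L^2}\to0$.
Since $|u|\leq1$, we have $|D|u|^2|\leq C(|u|^2+E(|Du|))$, and so
\begin{equation}\label{trace}
\rho\int_{\partial\Sigma^\rho}|u|^2\leq C\int_{\Sigma^\rho\setminus\Sigma^{2\rho}}|u|^2+C\rho\int\big(|u|^2+E(|Du|)\big).
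\end{equation}
It follows that $\int E(|Du|)+\rho^{-1}\sum_a\int(u_a^+-u_a^-)^2\leq C\alpha^2$.

For $v=u/\alpha$, the measure $|Dv|$ is therefore the sum of a function bounded in $L^2$ and a measure of mass $O(\alpha)$.
Hence $(|v|-\Lambda)^+$ has total variation at most $C/\Lambda+o(1)$.
By the embedding $BV\subset L^2$ in dimension two, $v$ subconverges strongly in $L^2$ to some $v_\infty$ of norm one.
The traces converge in $L^1$, since $|Dv|$ does not concentrate at the boundary, and the jumps tend to zero.
By lower semicontinuity, $v_\infty\in H^1(\Sigma)$ and $\frac12\int|\nabla v_\infty|^2\leq\liminf\alpha^{-2}\int E(|Du|)$.
The right side of \eqref{trace} is now $o(\alpha^2)$, so $Q(v_\infty,v_\infty)\leq0$.
But $v_\infty$ is orthogonal to every $\varphi_i$, which contradicts non-degeneracy.
\end{proof}

We fix this $\kappa$, then a small $\rho\leq\kappa$, and then $h$ much smaller than $\rho$ and $\kappa$.
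The next two lemmas hold for every tube radius in $[\rho/2,\rho]$.
In applying them to a given $S$, we may thus decrease the radius slightly so that $S$ is transverse to the boundary of the tube.
We keep the same notation, and $\mathbf m$ and $\Theta^\pm$ keep their original meaning.
For almost every $\theta$, the set $S\cap D_\theta$ is then a compact $C^1$ curve.
Let $\ell(\theta)$ be its length, and define its \emph{deficit}
\[
\Delta(\theta)=4\rho+J(u_1^+,u_1^-)+J(u_2^+,u_2^-)-\ell(\theta).
\]

\begin{lemma}\label{deficit}
If $S$ is admissible and $\mathbf m(S)=0$, then $\area S\geq|\Sigma|-\int_\Gamma\Delta\,d\theta$.
\end{lemma}
\begin{proof}
Over $\Sigma^\rho$ we compare $g$ with the product metric.
Let $(\nu_t,\nu_h)$ be the vertical and horizontal parts of the unit normal of $S$ in that metric, and let $\alpha=1-Ch$.
The ratio of the two area elements is at least
\[
\omega|\nu_t|+\alpha\Big(\sqrt{\nu_t^2+\alpha^2|\nu_h|^2}-|\nu_t|\Big).
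\]
Projection to $\Sigma^\rho$ takes $|\nu_t|dA$ to $n\,dA$, and it takes $|\nu_h|dA$ to a measure not smaller than $|Du|$.
By Jensen's inequality,
\[
\area(S\setminus T)\geq\int_{\Sigma^\rho}\sum_{i=1}^n\omega(y_i)+\alpha\int_{\Sigma^\rho}\Big(\sqrt{n^2+\alpha^2|Du|^2}-n\Big).
\]
The last integrand is non-negative and at least $\alpha^2E(|Du|)-(n-1)$, so it is at least $(1-\kappa)$ times the latter.
For small $h$, whether $n=1$ or $n\geq3$, we have
\[
\sum_i\omega(y_i)\geq1-\tfrac12(q+\kappa)|u|^2+(1-\kappa)(n-1).
\]
Hence
\[
\area(S\setminus T)\geq|\Sigma^\rho|+(1-2\kappa)\int E(|Du|)-\frac12\int(q+\kappa)|u|^2.
\]
Add $\area(S\cap T)\geq\int\ell\,d\theta$, use $|\Sigma|=|\Sigma^\rho|+4\rho|\Gamma|$, and apply Lemma \ref{coercive}.
\end{proof}

We next show that a slice with positive deficit contains a channel of definite width.
For $U\subset\mathsf C$ of finite measure, let $U^\pm$ be the symmetric difference of $U$ and $\mathsf C\cap\{\pm t_1t_2>0\}$.
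Given $a>0$, we say that $U\in\cC_a^\pm$ if there is a Lipschitz function $f:\mathsf C\to[0,a]$ such that:
\begin{enumerate}[(a)]
\item $|\nabla f|\leq1_{U^\pm}$ almost everywhere;
\item $f=0$ on one side of sign $\mp$ and far out along its two adjacent arms;
\item $f=a$ on the opposite side and far out along its two adjacent arms.
\end{enumerate}
Suppose $U\in\cC_a^+$ and $U'\in\cC_a^-$, with functions $f$ and $f'$.
Then $(f,f')$ maps a large truncation of $\mathsf C$ onto $[0,a]^2$ with degree $\pm1$.
As in Besicovitch's inequality, the area formula gives
\begin{equation}\label{apart}
a^2\leq\int|\nabla f||\nabla f'|\leq\|1_U-1_{U'}\|_{L^1}.
\end{equation}
We regard $R_\theta=R\cap D_\theta$ as a subset of $\mathsf C$.

\begin{lemma}\label{channel}
Let $S$ be admissible. For almost every $\theta$ the following hold:
\begin{enumerate}[(i)]
\item $\ell(\theta)\geq4\rho-Ch$ and $\Delta(\theta)\leq Ch$;
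\item if $\ell(\theta)<5\rho$, then $\theta\in\Theta^+(S)\cup\Theta^-(S)$;
\item if $\Delta(\theta)\geq C_1a>0$, then for one choice of sign $\theta\in\Theta^\pm(S)$ and $R_\theta\in\cC_a^\pm$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call an arc of $S\cap D_\theta$ \emph{long} if it joins different ends.
It then has length at least $2\rho-Ch$.
Each end carries an odd number of endpoints of long arcs, so there are at least two long arcs.
This gives (i).

If $\ell<5\rho$ there are exactly two, $A$ and $A'$.
Being disjoint, they cut off two opposite sides, say the negative ones.
The other components are closed curves or arcs returning to the same end.
So the positive sides lie in a single component $W\subset R_\theta^+$ of $D_\theta\setminus S$, which gives (ii).

Now let $\Delta\geq C_1a$, so that $a\leq Ch$ and $\ell\leq4\rho+Ch$.
The components other than $A,A'$ have total length at most $Ch$, and each of $A,A'$ stays within $Ch$ of its own two arms.
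Let $L$ be the union of the side cut off by $A$ and the two ends met by $A$, and define $L'$ likewise.
Let $f(y)$ be the minimum of $a$ and the infimum of the Euclidean length of $\gamma\cap W$ over paths $\gamma$ from $L$ to $y$.
If $f=a$ on $L'$, then $f$, extended by constants, proves (iii).

Otherwise some path from $L$ to $L'$ has length less than $a$ in $W$.
It has a subpath, running in $W$ and in the discs bounded by closed curves, which starts on $A$, on an end met by $A$ or on an arc returning to such an end, and finishes on the corresponding set for $A'$.
Its endpoints are within $Ch$ of each other, so they are far from the ends.
Hence they lie on $A$ and $A'$.

Shorten this subpath so that it visits each outermost disc at most once.
Take two copies of it, and lead them round each such disc along complementary arcs of the boundary.
Together with the two halves of $A$ and of $A'$, they form two paths $\gamma_1,\gamma_2$, where $\gamma_b$ joins the two ends on $\Sigma_b$.
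If $z$ is the total length of the returning arcs, then
\[
\ell(\gamma_1)+\ell(\gamma_2)\leq\ell(\theta)-z+Ca.
\]
A returning arc joins two terms of opposite sign in the sum defining $u$.
So the endpoints of $\gamma_b$ have heights within $Cz$ of $u_b^\pm$, and replacing them by $u_b^\pm$ changes the terms $J$ by at most $Chz/\rho\leq z$ in total.
Lemma \ref{length} now gives $\Delta\leq Ca$, which is false if $C_1$ is large.
\end{proof}

Given an integer $k\geq2$, put $k_i=k$ if signed functions on $\Gamma_i$ are periodic, and $k_i=k+\frac12$ otherwise.
Let $\cP_i$ be the space of signed trigonometric polynomials on $\Gamma_i$ with frequencies less than $k_i$, and let $\cP=\bigoplus\cP_i$.

\begin{definition}
A continuous signed function $s$ with $|s|\leq1$ is \emph{compatible} with $S$ if it is non-zero on every component of $\Gamma$ and the closure of $\{\pm s>0\}$ lies in $\Theta^\pm(S)$ for both signs.
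\end{definition}

The compatible functions form a convex set.
A compatible function remains compatible with all admissible surfaces in a small neighbourhood of $S$.

\begin{proposition}\label{coarse}
Given $\delta>0$, there are $\gamma>0$, $k\geq2$ and signed functions $\sigma_S\in L^1(\Gamma)$, depending continuously on $R\in L^1$, with the following properties.
For every admissible $S$ with $\area S<|\Sigma|+\rho$:
\begin{enumerate}[(i)]
\item a compatible function exists;
\item $\dist_{L^1}(\sigma_S,\cP)<\gamma$;
\item if $\area S\leq|\Sigma|-\delta$ and $\mathbf m(S)=0$, then $\int_\Gamma\sigma_Ss>\gamma$ for some compatible $s$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\area(S\setminus T)\geq(1-Ch^2)|\Sigma^\rho|$.
By Lemma \ref{channel}(i) and the area bound, each $\Gamma_i$ contains a set of positive measure on which $\ell<5\rho$.
Then Lemma \ref{channel}(ii) gives (i).

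Put $\delta_1=\delta/(1+|\Gamma|)$, $a=\delta_1/C_1$, $\gamma=a^2\delta_1/2$ and
\[
\sigma_S(\theta)=\min\{a^2,\dist_{L^1}(R_\theta,\cC_a^-)\}-\min\{a^2,\dist_{L^1}(R_\theta,\cC_a^+)\}.
\]
This is a $2$-Lipschitz function of $R_\theta\in L^1(\mathsf C)$.
The perimeter of $R\cap T$ is bounded, so $\sigma_S$ has uniformly bounded variation.
Thus (ii) holds for large $k$.

In case (iii), Lemma \ref{deficit} and $\Delta\leq1$ show that $\Delta\geq\delta_1$ on a set $G$ of measure at least $\delta_1$.
By Lemma \ref{channel}(iii) and \eqref{apart}, at almost every $\theta\in G$ we have $\theta\in\Theta^\pm(S)$ and $\sigma_S(\theta)=\pm a^2$, with the same sign.
Take a compatible $s$ close in $L^1$ to $1_G\operatorname{sign}\sigma_S$.
\end{proof}

We now define the smoothings.
Let $H_i$ be the hemisphere of those $p_i\in\cP_i\oplus\R\cos k_i\theta$ with $\|p_i\|_{L^2}=1$ and non-negative last coefficient.
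Its boundary is the unit sphere of $\cP_i$.
Put $H=\prod H_i$.
Fix a smooth cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
For small $\mu>0$ and $p\in H$, let $F_p$ be the surface that equals $\Sigma$ away from $\Gamma$ and is given near $\Gamma$ by
\[
t_1t_2+\mu^3p(\vartheta)\chi(r/\mu)=0.
\]
It is admissible, and it is singular only at the multiple zeros of $p$ on $\Gamma$.
The $F_p$ form a family, and the part of $F_p$ in $\{r\leq2\mu\}$ has area $O(\mu)$.
Where $\pm p>0$, the diagonal $t_1=\pm t_2$ misses $F_p$.

The following lemma is the only place where the topology of the surfaces enters.

\begin{lemma}\label{genus}
Let $p\in\partial H$, and let $S$ be obtained from $F_p$ by an ambient isotopy in the interior of $N_h$.
Then no function compatible with $S$ is orthogonal to $\cP$.
\end{lemma}
\begin{proof}
Suppose $s$ is compatible and orthogonal to $\cP$.
Then $s$ changes sign at least $2k_i$ times on each $\Gamma_i$.
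Otherwise, by parity, it changes sign at most $2k_i-2$ times, and a product $\pm\prod_l\sin\frac12(\theta-\theta_l)\in\cP_i$ has the same sign as $s$.
So there are $2k_i$ slices along $\Gamma_i$ containing simple arcs, disjoint from $S$, which alternately join the positive and the negative sides.
After a small perturbation of $p$ in $\partial H$, we may assume that $p$ has only simple zeros, so that $S$ is smooth.

Each arc lies in a disc.
By an isotopy of $N_h$ we can therefore assume that the arcs are the diagonals at the maxima and minima of $p^*=(\cos k_i\theta)_i$.
Let $F^*=F_{p^*}$.
The set $N_h\setminus F^*$ is an open regular neighbourhood of the union of $\partial N_h$ and the arcs.
So the complement of this union is an open interval bundle over $F^*$.

The region bounded by $S+F^*$ misses the arcs, because its boundary misses them and it misses their endpoints.
Hence the projection $S\to F^*$ takes the mod $2$ fundamental class to the fundamental class.
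By Poincar\'e duality, the mod $2$ Betti numbers satisfy $b_1(S)\geq b_1(F^*)$.

On the other hand, let $z_i\leq2k_i$ be the number of zeros of $p_i$.
At least one inequality is strict, since $p\in\partial H$.
In the tube, $\vartheta$ has one saddle on $F_p$ for each zero, so the Euler characteristic of $F_p$ is that of $\Sigma$ minus $\sum z_i$.
The part of $F_p$ in the $i$-th tube is connected if $z_i>0$, and has at most two components otherwise.
Therefore
\[
b_1(S)-b_1(F^*)\leq\sum_i\big(z_i-2k_i+2\cdot1_{\{z_i=0\}}\big)<0,
\]
a contradiction.
\end{proof}

Fix a compact domain $N$ with smooth boundary which contains $N_{h/2}$ and lies in the interior of $N_h$.
Choose vector fields $Z_i$, supported in the interior of $N$, whose normal parts on $\Sigma$ are the $\varphi_i$.
Let $B\subset\R^I$ be a closed ball of small radius $v_0$ about the origin.
For $v\in B$ let $\phi_v$ be the time one flow of $\sum v_iZ_i$, and define
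\[
\Phi_0(v,p)=\phi_v(F_p),\qquad(v,p)\in B\times H.
\]
The second variation formula gives
\begin{equation}\label{upper}
\area\Phi_0(v,p)\leq|\Sigma|-c|v|^2+O(\mu).
\end{equation}
Also $\langle\mathbf m(\Phi_0(v,p)),v\rangle>0$ on $\partial B\times H$, because the height over $\Sigma^\rho$ is $\sum v_i\varphi_i+O(|v|^2)$.
If $I=0$, then $B$ is a point and $\partial B$ is empty.

We call a deformation of $\Phi_0$ in $N$ \emph{allowed} if it is trivial on $\partial B\times H$ and keeps the area below $|\Sigma|+\rho$.

\begin{theorem}\label{width}
Given $\delta>0$, choose $k$ as in Proposition \ref{coarse} and then $\mu$ sufficiently small.
Every allowed deformation of $\Phi_0$ ends with a family containing a surface of area greater than $|\Sigma|-\delta$.
\end{theorem}
\begin{proof}
Let $S_{x,\tau}$, with $x=(v,p)$, be an allowed deformation.

\begin{claim}
There is a continuous choice of functions $s_{x,\tau}$, compatible with $S_{x,\tau}$, such that:
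\begin{enumerate}[(a)]
\item $\int\sigma_Ss_{x,\tau}>\gamma$ whenever $S=S_{x,\tau}$ has $\area S\leq|\Sigma|-\delta$ and $\mathbf m(S)=0$;
\item $\int_{\Gamma_i}p_is_{x,0}>0$ whenever $v=0$ and $p_i\in\partial H_i$.
\end{enumerate}
\end{claim}
For small $\mu$ we have $\area F_p>|\Sigma|-\delta$, so the two conditions are never imposed at the same point.
Condition (a) can be met at any given point by Proposition \ref{coarse}.
Condition (b) is met by a function supported near a maximum of $|p_i|$ on each $\Gamma_i$.
Both conditions are convex in $s$, are imposed on closed sets, and persist at nearby parameters.
A partition of unity proves the claim.

Let $\Pi$ be the $L^2$ projection onto $\cP$, and define
\[
\Psi_\tau:B\times H\to\R^I\times\cP,\qquad\Psi_\tau(x)=\big(\mathbf m(S_{x,\tau}),\Pi s_{x,\tau}\big).
\]
The first component does not vanish on $\partial B\times H$.
The second does not vanish on $B\times\partial H$, by Lemma \ref{genus}.
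So the degree of $\Psi_\tau$ at the origin is defined and independent of $\tau$.

\begin{claim}
This degree is $\pm1$.
\end{claim}
In the second component of $\Psi_0$, replace $v$ by $\lambda v$ and let $\lambda$ decrease from $1$ to $0$.
Then deform the first component linearly to $v$, and the second linearly to $\Pi p$.
No zero appears on the boundary, by $\langle\mathbf m,v\rangle>0$, Lemma \ref{genus} and (b).
The final map $(v,p)\mapsto(v,\Pi p)$ is a homeomorphism onto a product of balls about the origin, which proves the claim.

Hence $\Psi_1(x)=0$ for some $x$.
The surface $S=S_{x,1}$ has $\mathbf m(S)=0$, and $s=s_{x,1}$ is orthogonal to $\cP$.
Proposition \ref{coarse}(ii) gives $\int\sigma_Ss<\gamma$, so $\area S>|\Sigma|-\delta$ by (a).
\end{proof}

\section{Area of Nearby Surfaces}

We now prove that a nearly minimal embedded surface close to $\Sigma$ has smaller area, by an amount that controls its distance from $\Sigma$.
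In this section constants may depend on the fixed radius $\rho$.

\begin{proposition}\label{isolation}
Let $S_j\subset N$ be closed embedded surfaces converging to $\Sigma$ as varifolds.
Suppose their mean curvatures satisfy $|H_{S_j}|\leq\kappa_jd$, with $\kappa_j\to0$.
Then, for all large $j$,
\[
\area S_j<|\Sigma|-\int_{S_j}d^2.
\]
\end{proposition}
\begin{proof}
Suppose the inequality fails along a subsequence.
We drop the index $j$ and put $\eps^2=\int_Sd^2>0$.
By the monotonicity formula $\max_Sd\to0$, so we may define the tubes using $h=h_j\to0$ with $\max_Sd=o(h)$.
Fix $\lambda\in(0,\rho]$.
For large $j$, Allard's theorem \cite{allard} and elliptic estimates show that $S\setminus T(\lambda)$ is the graph of a section $u$ over $\Sigma^\lambda$, with $\|u\|_{C^{1,1/2}}\leq C_\lambda\eps$.
Since $\Sigma$ is minimal, $\area(S\setminus T)=|\Sigma^\rho|+O(\eps^2)$.
Therefore
\begin{equation}\label{tubearea}
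\area(S\cap T)-4\rho|\Gamma|\geq-C\eps^2.
\end{equation}

Almost every slice of $S$ consists of two arcs $A,A'$ and closed curves of total length $z(\theta)$.
Let $b(\theta)=o(h)$ be the distance from $A$ to $A'$ in the slice.
Inserting a shortest segment twice, we rearrange $A\cup A'$ into two paths $\gamma_1,\gamma_2$, where $\gamma_a$ joins the two ends on $\Sigma_a$.
Put $X=X(\gamma_1)+X(\gamma_2)$ and $\xi=\ell(\theta)-4\rho$.
Lemma \ref{length} gives
\begin{equation}\label{excess}
\tfrac12X+z\leq\xi+2b+C\eps^2.
\end{equation}
Define
\[
\cT=\int_{S\cap T}\langle\nu,e\rangle^2,\qquad\cE=\cT+\int_\Gamma(X+z+b)\,d\theta.
\]

We record three consequences of the definitions.
First, by \eqref{coarea}, the area measure of $S\cap T$ differs from the measure $d\ell\,d\theta$ on the paths $\gamma_1,\gamma_2$ by a measure of total variation at most $C\cE$.
Second, the part of $\gamma_a$ in $\{|x_a|\leq\lambda'\}$ has length at most $C(\lambda'+X)$ for every $\lambda'>0$, and Lemma \ref{length}, applied in $T(\lambda)$, gives
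\begin{equation}\label{sup}
\sup_{\gamma_a\cap T(\lambda)}t_a^2\leq C_\lambda\eps^2+C\lambda X.
\end{equation}
Third,
\begin{equation}\label{tilt}
\int_\Gamma\int_{\gamma_a\cap S}\big(t_a^2+|\nabla^St_a|^2\big)\,d\ell\,d\theta\leq C(\eps^2+\cE).
\end{equation}
Indeed, the integral of the squared derivative of $t_a$ along $\gamma_a$ is at most $CX$.
The derivative in the orthogonal direction in $S$ is at most $C(|t_a|+|\langle\nu,e\rangle|)$, by \eqref{theta}.

\begin{claim}
If $G=\{\theta:b>\xi^++\eps^2\}$, then $\int_Gb\,d\theta\leq C\cT$.
\end{claim}
For $\theta\in G$ let $y\in A$ be the endpoint of the shortest segment.
We show that there is $K$ such that, for all large $j$ and all $\theta\in G$,
\begin{equation}\label{neck}
\int_{S\cap B(y,Kb)}\langle\nu,e\rangle^2\geq b^2/K.
\end{equation}
If not, rescale by $1/b$ about $y$ along a sequence with $j,K\to\infty$.
The limit is a stationary integral varifold in $\R^3$ whose tangent planes contain $e$, so it is a product $W\times\R$.
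By monotonicity and $S\to\Sigma$, its density ratios are at most $2$.
The varifold $W$ is a geodesic net in the plane \cite{aa}.

By \eqref{excess} we have $X\leq Cb$.
So the rescaled $\gamma_a$ converge to paths along which $x_a\to\pm\infty$ and $t_a=o(|x_a|)$.
Apart from a bounded segment these paths lie in the support of $W$, which therefore goes to infinity in four distinct directions.
Thus $W$ is not a union of parallel lines, and it has a vertex.
A vertex of density $3/2$ has three edges of multiplicity one.
By Allard's theorem a small circle about it would meet the closed surface $S$ transversally in three points, which is impossible.
So the vertex has density $2$, and $W$ is a cone with four rays of multiplicity one.

The convergence is now $C^1$ away from the axis.
In any fixed annulus about the vertex, the rescaled slice consists of four arcs that cross the annulus.
Both $A$ and $A'$ meet a fixed bounded set, so both come arbitrarily close to the vertex.
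This contradicts the fact that their rescaled distance is one, and proves \eqref{neck}.

The ball in \eqref{neck} lies over an interval $I_\theta$ centred at $\theta$, of length $CKb(\theta)$.
By Vitali's lemma there are disjoint intervals $I_{\theta_l}$ such that every $\theta\in G$ lies in some $5I_{\theta_l}$ with $b(\theta)\leq2b(\theta_l)$.
Hence $\int_Gb\leq C\sum_lb(\theta_l)^2\leq C\cT$.

\begin{claim}
$\cE\leq C\eps^2$.
\end{claim}
Let $Y_a=x_a\partial_{x_a}+t_a\partial_{t_a}$ and $Y=(1-\beta)Y_1+\beta Y_2$.
Both $Y_a$ vanish on $\Gamma$, and their derivative there is the projection onto the normal plane of $\Gamma$.
Thus $Y_1-Y_2=O(r^2)$, the field $Y$ is $C^1$, and
\[
\dv_SY=1+\langle\nu,e\rangle^2+O(r).
\]
On $V_a$ we can say more.
There $\dv Y=2+Y(\log\omega)=2+O(t_a^2)$, and $\partial_{t_a}$ is an eigenvector of the symmetrised derivative of $Y$ with eigenvalue one.
So, for either value of $a$ and everywhere in $T$,
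\[
\big|\dv_SY-1-\langle\nu,e\rangle^2\big|\leq C\big(t_a^2+r|\nabla^St_a|^2+r\,1_{\{r\leq3|t_a|\}}\big).
\]
We use this bound on $\gamma_a$.
By \eqref{sup}, \eqref{tilt} and the length bound, the total error in $T(\lambda)$ is at most $C\lambda\cE+C_\lambda\eps^2$.
In $T\setminus T(\lambda)$ the surface is a graph, and the error is at most $C_\lambda\eps^2$.

Cut off $Y$ by the factor $\chi(|x_a|/\rho)$ on each arm.
Where $\rho\leq|x_a|\leq2\rho$, the tangential divergence is $\partial_{x_a}\big(x_a\chi(|x_a|/\rho)\big)+O(\eps^2)$.
This region therefore contributes $-4\rho|\Gamma|+O(\eps^2)$ to the first variation.
Since $|\langle Y,\nu\rangle|\leq C(|t_a|+|\nabla^St_a|)$, the mean curvature term is $o(\eps^2+\cE)$.
The first variation formula gives
\[
\area(S\cap T)-4\rho|\Gamma|+\cT\leq(C\lambda+o(1))\cE+C_\lambda\eps^2.
\]
Call the right side $\cE'$.
With \eqref{tubearea} we obtain $\cT\leq C\cE'$ and $\int\xi\leq\cE'$.

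Where $\xi<0$, either $\theta\in G$ or $b\leq\eps^2$.
So \eqref{excess} and Claim 1 give $\int\xi^-\leq C\cE'$, and then $\int\xi^+\leq C\cE'$.
By the definition of $G$ it follows that $\int b\leq C\cE'$, and by \eqref{excess} that $\cE\leq C\cE'$.
These constants do not depend on $\lambda$, so the claim follows on choosing $\lambda$ small.

\begin{claim}
A subsequence of $u/\eps$ converges to a non-trivial Jacobi field on $\Sigma$.
\end{claim}
A subsequence converges in $C^1$ on each $\Sigma^\lambda$ to a section $v$.
By \eqref{tilt} it has finite Dirichlet energy.
The oscillation bound in $T(\lambda)$ gives
\[
\int_\Gamma|v(\lambda,\theta)-v(-\lambda,\theta)|^2\,d\theta\leq C\lambda
\]
on each sheet, so $v\in H^1(\Sigma)$.
The length bound, \eqref{sup} with $\lambda=\rho$, and $d\leq h\to0$ give
\[
\int_{S\cap T(\lambda)}d^2\leq(C\lambda+o(1))\eps^2.
\]
Hence $\|v\|_{L^2}=1$.

Let $Z$ be a smooth ambient vector field.
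On $\gamma_a\cap S$, the function $\dv_SZ$ differs from the value of $\dv_{\Sigma_a}Z$ at the point with coordinates $(x_a,\theta,0)$ by at most $C(|t_a|+|\nabla^St_a|)$.
By \eqref{metric}, replacing $d\ell$ by $dx_a$ causes a total error $O(\eps^2)$.
So \eqref{tilt} and the Cauchy-Schwarz inequality give
\[
\Big|\int_{S\cap T(\lambda)}\dv_SZ-\int_{\Sigma\cap T(\lambda)}\dv_\Sigma Z\Big|\leq C\sqrt\lambda\,\eps+C\eps^2.
\]
On the other hand, $\int_S\dv_SZ=o(\eps)$ and $\int_\Sigma\dv_\Sigma Z=0$.

Let $L_Z(v,\nabla v)$ be the linearisation at zero of the integrand $\dv_SZ\,dA$ on normal graphs.
Dividing by $\eps$ and passing to the limit, we find $|\int_{\Sigma^\lambda}L_Z(v,\nabla v)|\leq C\sqrt\lambda$.
Hence $\int_\Sigma L_Z(v,\nabla v)=0$.
This integral equals $Q(v,Z^\perp)$: for smooth sections this is the linearisation of the first variation formula, and it extends to $H^1$ by density.
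Since $Z^\perp$ is an arbitrary smooth normal section, $v$ is a Jacobi field.

The last claim contradicts the non-degeneracy of $\Sigma$.
\end{proof}

\section{Applications}

We combine Theorem \ref{width} and Proposition \ref{isolation} to obtain the main result.

\begin{theorem}\label{main}
Let $(M,g)$ be a Riemannian $3$-manifold.
Let $\Sigma$ be a closed immersed minimal surface in $M$ which is non-degenerate, has simple crossings and is not embedded.
Then there are closed embedded minimal surfaces $S_j$, with $\area S_j<|\Sigma|$, which converge to $\Sigma$ as varifolds.
\end{theorem}
\begin{proof}
Keep $\rho$, $h$ and $N$ as in Section 3.
By a conformal change near $\partial N$, choose a metric $g'\geq g$ which equals $g$ on $N_{h/3}$ and makes $\partial N$ strictly convex.
Given $h'<h/8$, let $f\geq0$ be a smooth function on $N$, constant near $\partial N$, whose zero set is $N_{h'}$.
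Put $g_\Lambda=(1+\Lambda f)g'$, and write $\area_\Lambda$ for its area.

\begin{claim}
For every small $\delta>0$ there are $\Lambda\in(0,\sqrt\delta)$ and a closed embedded $g_\Lambda$-minimal surface $W$, with multiplicities, such that
\[
\big|\area_\Lambda W-|\Sigma|\big|\leq\delta,\qquad\int_Wf\,dA_{g'}\leq16\sqrt\delta.
\]
Moreover, $W$ is a varifold limit of admissible surfaces.
\end{claim}
Choose $v_0$ so small that $\phi_v(\Sigma)\subset N_{h'/2}$ for $v\in B$.
Let $\delta<\min\{cv_0^2/4,\rho/4\}$, with $c$ as in \eqref{upper}.
Take $k$ and $\mu$ as in Theorem \ref{width}.
Decreasing $\mu$, we may assume that $\Phi_0$ lies in $N_{h'}$, that its area is at most $|\Sigma|+\delta$, and that its area on $\partial B\times H$ is at most $|\Sigma|-3\delta$.

Let $w(\Lambda)$ be the infimum of $\max\area_\Lambda\Phi$ over the families $\Phi$ reached by allowed deformations.
This class does not depend on $\Lambda$, so $w$ is non-decreasing.
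Since $g_\Lambda\geq g$, with equality on $N_{h'}$, Theorem \ref{width} gives
\[
|\Sigma|-\delta\leq w(\Lambda)\leq|\Sigma|+\delta.
\]
Hence $w$ is differentiable at some $\Lambda\in(0,\sqrt\delta)$ with $w'(\Lambda)\leq3\sqrt\delta$.

Take $\Lambda_j\downarrow\Lambda$ and $\eta_j=4\sqrt\delta(\Lambda_j-\Lambda)$.
For large $j$ there are families $\Phi_j$ in the class with $\max\area_{\Lambda_j}\Phi_j\leq w(\Lambda)+\eta_j$.
If a member $S$ of $\Phi_j$ has $\area_\Lambda S\geq w(\Lambda)-2\eta_j$, then
\[
(\Lambda_j-\Lambda)\int_Sf\,dA_{g'}\leq3\eta_j.
\]
Lemma \ref{minmax} applies in $(N,g_\Lambda)$, because a deformation of the kind excluded there would be allowed and would contradict the definition of $w(\Lambda)$.
This proves the claim.

Keep $h'$ fixed and let $\delta\to0$.
By the monotonicity formula, the support of $W$ is eventually contained in $N_{2h'}$.
There its mean curvature for $g$ is at most $C\sqrt\delta\,|\nabla f|$, and $\nabla f=0$ on $N_{h'}$.
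Now take $h'=h_j'\to0$, with $\delta$ small enough at each step.
We obtain surfaces $W_j\subset N_{2h_j'}$ such that, for the metric $g$,
\[
|H_{W_j}|\leq d/j,\qquad\big|\area W_j-|\Sigma|\big|\leq(h_j')^5.
\]

\begin{claim}
$W_j$ converges to $\Sigma$, and it has multiplicity one for large $j$.
\end{claim}
Any limit is a stationary integral varifold of mass $|\Sigma|$ supported in $\Sigma$.
By the Constancy Theorem it has constant integer multiplicity on each component of $\Sigma\setminus\Gamma$.
These multiplicities are positive, since admissible surfaces meet almost every fibre over $\Sigma^\rho$.
Comparing masses, they all equal one.
Each component of $W_j$ has area bounded below, so it cannot concentrate near $\Gamma$.
It therefore meets the region where Allard's theorem gives multiplicity one.

We may now apply Proposition \ref{isolation} to $S_j=W_j$.
It gives
\[
\int_{S_j}d^2<|\Sigma|-\area S_j\leq(h_j')^5.
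\]
If $S_j$ had a point with $d\geq h_j'$, the monotonicity formula would give $\int_{S_j}d^2\geq c(h_j')^4$.
So for large $j$ the surface $S_j$ lies in the interior of $N_{h_j'}$, where $g_\Lambda=g$.
Hence $S_j$ is minimal for $g$.
\end{proof}

Since $\Sigma$ is not embedded, B. Sharp's compactness theorem \cite{sharp} shows that the index of $S_j$ tends to infinity.
The theorem applies, for example, to any two distinct connected closed embedded totally geodesic surfaces that meet in a hyperbolic $3$-manifold.
It does not recover Lawson's sequence, because great spheres are degenerate.

For a closed $3$-manifold, let $\cM$ be the space of closed embedded minimal surfaces with multiplicity one, and let $\overline{\cM}$ be its closure as varifolds.
We call the metric \emph{regular} if every element of $\cM$ is non-degenerate and any two distinct connected elements are transverse.
White proved that both properties hold for generic metrics \cite{white-bumpy,white-transverse}.

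\begin{corollary}\label{sums}
Let $(M,g)$ be a closed connected $3$-manifold with a regular metric, and let $\Sigma_1,\ldots,\Sigma_l\in\cM$ be distinct and connected.
\begin{enumerate}[(i)]
\item The sum $\Sigma_1+\cdots+\Sigma_l$ lies in $\overline{\cM}$.
\item If $\textup{Ric}(g)>0$, then $V+V'\in\overline{\cM}$ for all distinct $V,V'\in\overline{\cM}$. In particular, if $l\geq2$, then $m_1\Sigma_1+\cdots+m_l\Sigma_l\in\overline{\cM}$ for all positive integers $m_i$.
\end{enumerate}
\end{corollary}
\begin{proof}
If $S,S'\in\cM$ have no common component, then either $S\cup S'$ is embedded or Theorem \ref{main} applies to it.
In both cases $S+S'\in\overline{\cM}$.

For (i), suppose by induction that $S_j\in\cM$ converges to $\Sigma_1+\cdots+\Sigma_{l-1}$.
For large $j$, the surface $\Sigma_l$ is not a component of $S_j$.
So $S_j+\Sigma_l\in\overline{\cM}$, and we pass to the limit.

In (ii), every element of $\cM$ is connected by Frankel's theorem.
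Sequences converging to $V$ and $V'$ are eventually distinct, so they have no common component, and we pass to the limit again.
For the last statement, start from $\Sigma_1+\Sigma_2$ and add one surface at a time.
\end{proof}

For positive Ricci curvature, the areas of min-max minimal hypersurfaces are known to tend to infinity \cite{zhou}.
For regular metrics in dimension three, we can now show that the set of all areas has no gaps of definite size at infinity.

\begin{corollary}
Let $(M,g)$ be a closed connected $3$-manifold with a regular metric of positive Ricci curvature.
For every $\eps>0$ there is $A_0$ such that each interval $(A,A+\eps)$ with $A\geq A_0$ contains the areas of infinitely many connected closed embedded minimal surfaces.
\end{corollary}
\begin{proof}
By \cite{mn} there are two distinct elements of $\cM$, and they meet by Frankel's theorem.
The surfaces given by Theorem \ref{main} have areas converging to the sum of the two areas strictly from below.
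So there are $S,S'\in\cM$ with areas $a<a'<a+\eps$.

For a fixed value of $m+m'$, the numbers $ma+m'a'$ with $m,m'\geq1$ form a progression of step $a'-a$.
Consecutive progressions overlap once $m+m'$ is large.
Hence $(A,A+\eps)$ contains such a number for every large $A$.
By Corollary \ref{sums}, the varifold $mS+m'S'$ is a limit of elements of $\cM$.
It is not itself in $\cM$, so infinitely many of those elements are distinct.
\end{proof}

We have not treated tangencies or triple points, beyond the case of Corollary \ref{sums}.
Near a triple point the slices no longer separate the three double curves, and the lower bound of Section 3 would need a further idea.

\end{document}
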